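\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BM}{{\rm(BM)}}

\begin{document}

\title[Finite groups with alternating composition factors]
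{Galois cohomology of finite groups with\\ alternating composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demeio recently showed that the Brauer--Manin obstruction governs the Galois cohomology of finite solvable groups over number fields. We pass to non-solvable groups, allowing non-split extensions. We prove that
(1) a finite group whose composition factors are cyclic or alternating of degree $\ne6$ is a Galois group over every number field, provided that the last term of its derived series has no composition factor of order $3$;
(2) every extension of a product of symmetric groups by a solvable group is a Galois group over $\Q$;
and (3) the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation for embedding problems whose kernel is an extension of $S_n^m$ ($n\ge5$, $n\neq 6$) by a group of odd order.
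In particular, for $p\ne3$ every extension of $A_n$ by a finite $p$-group is the Galois group of a totally real number field.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Throughout, $k$ is a number field with algebraic closure $\kbar$. For a field $K$ of characteristic $0$ we denote its absolute Galois group by $\Gamma_K$, and we set $\Gamma=\Gamma_k$ and $\Gamma_v=\Gamma_{k_v}$ for a place $v$ of $k$. Homomorphisms from profinite groups are continuous. An \emph{extension of $Q$ by $R$} is a group with normal subgroup $R$ and quotient $Q$.

\subsection*{From reductive groups to finite groups}
Borovoi and Kang \cite{BK} compare the Galois cohomology of a reductive group $\mathbf G$, not necessarily connected, with that of the crossed module $\mathbf G^{\rm sc}\to\mathbf G$. When $\mathbf G$ is quasi-connected, its component group is commutative and they obtain an abelian group. For a finite group $G$ the crossed module is $1\to G$, and the comparison gives no information. The part of the theory that remains to be understood is therefore that of a non-commutative component group.

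For a finite group $G$, the set $H^1(k,G)$ consists of the conjugacy classes of homomorphisms $\Gamma\to G$. The most basic question about it is whether it contains a surjective class; this is the inverse Galois problem. A conjecture of Colliot-Th\'el\`ene \cite[Conjecture 14.1.2]{CTS} predicts more, namely that the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation on homogeneous spaces of $\SL_d$ with finite stabilizers. This was proved for commutative stabilizers by Borovoi \cite{Bor}, for supersolvable ones by Harpaz and Wittenberg \cite{HW20}, and for solvable ones by Demeio \cite{Dem}. See \cite{HLL} for the related problem of real approximation. Here we go beyond solvable groups.

\subsection*{Alternating composition factors}
We denote by $G^\infty$ the last term of the derived series of $G$. Our main result is the following.

\begin{theorem}[Corollary \ref{c:main}]\label{t:main-intro}
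Let $G$ be a finite group whose non-abelian composition factors are alternating groups $A_n$ with $n\ne6$. Assume that $G^\infty$ has no composition factor of order $3$. Then for every number field $k$ and every finite set $S$ of places of $k$ there is a Galois extension of $k$ with group $G$ in which all places of $S$ split completely.
\end{theorem}

Theorem \ref{t:admissible} below is more general. It allows chief factors of $3$-power order that have a complement, and it allows $A_6$ when only automorphisms from $S_6$ occur.

Solvable groups are Galois groups by Shafarevich's theorem, and alternating groups by Hilbert's. The classical embedding theorems combine these two cases as long as the abelian chief factors lying below a non-abelian one have complements; see \cite[Chapter IV]{MM} and \cite[Section 9.6]{NSW}. The difficulty lies in the factors without complement, that is, in Frattini extensions of non-solvable groups. For these, the general results that we know of concern central extensions, such as Mestre's theorem on the double covers of $A_n$ \cite{Mes}. Theorem \ref{t:main-intro} places no condition on the modules or on the extension classes, and the alternating factors may be permuted in any way.

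\begin{examples}\label{ex:intro}
The following groups are Galois groups over every number field.
\begin{enumerate}
\item[(a)] Every extension of $A_n$, $n\ge5$, by a solvable group of order prime to $3$ (for $n=6$ use Theorem \ref{t:admissible}). This includes the groups $\SL_2(\Z/5^r)$ and all finite quotients of the universal $p$-Frattini cover of $A_n$ for $p\ne3$.
\item[(b)] Every group of order not divisible by $9$ whose only non-abelian composition factor is $A_5$.
\item[(c)] Every group whose composition factors are cyclic of order $\neq3$ or alternating of degree $\neq6$, in any order and with any multiplicities.
\end{enumerate}
\end{examples}

\subsection*{Extensions of symmetric groups}
When the non-solvable quotient is a product of symmetric groups and $k=\Q$, no condition at the prime $3$ is needed.

\begin{theorem}[Theorem \ref{t:sym}]\label{t:sym-intro}
Every extension of $S_{n_1}\times\dots\times S_{n_r}$ by a finite solvable group is the Galois group of a totally real extension of $\Q$.
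\end{theorem}

We also obtain the full local-global principle for a class of non-solvable stabilizers. Let $N$ be a normal subgroup of a finite group $G\subset\SL_d(k)$, and let $L/k$ be a Galois extension with group $G/N$. Then
\begin{equation}\label{e:X}
X(L,G)=(\Spec L\times_k\SL_d)/G
\end{equation}
is a homogeneous space of $\SL_d$ with geometric stabilizer $N$. It has a $k$-point if and only if $\Gamma\to\Gal(L/k)$ lifts to $G$.

\begin{theorem}[Theorem \ref{t:odd}]\label{t:odd-intro}
Assume that $N$ is an extension of $S_n^m$ by a group of odd order, where $n\ge5$ and $n\ne6$. Then the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation on a smooth compactification of $X(L,G)$.
\end{theorem}

All three theorems use Demeio's theorem, which at present is a preprint. We do not remove the condition at $3$ from Theorem \ref{t:main-intro}; see Remark \ref{r:three}. Nor do we prove Colliot-Th\'el\`ene's conjecture for the groups in that theorem.

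\subsection*{Idea of proof of Theorem \ref{t:main-intro}}
By induction we reduce to normal subgroups $R\subset N$ of $G$ with $N/R\cong A_n^m$ and $R$ solvable of order prime to $3$, and we may assume given a homomorphism $\rho\colon\Gamma\to G$ that is surjective modulo $N$. We deform $\rho$ modulo $R$ in a one-parameter family with geometric monodromy $N/R$ and inertia groups of order $3$. The lifts to $G$ of the members of this family are described by a variety fibred over the line in homogeneous spaces with stabilizer $R$. Because $3$ does not divide $|R|$, every fibre is split, even above the branch points. So Demeio's theorem for the fibres passes to the total space. The total space has a rational point coming from $\rho$, and we move this point until the corresponding homomorphism becomes surjective.

Several ingredients are due to others. Deducing surjectivity from approximation is an idea of Ekedahl \cite{Eke} and Colliot-Th\'el\`ene. The fibration method was applied to finite groups by Harari \cite{Har07} and by Harpaz and Wittenberg \cite{HW20}. The families with inertia of order $3$ are Mestre's. He and Serre observed that inertia of odd order makes the obstruction to a central lifting by $\Z/2$ constant \cite[Chapter 9]{Ser}, and Proposition \ref{p:coprime} is an arithmetic substitute for this observation that applies to arbitrary solvable kernels. The treatment of permuted simple factors follows the theory of GAR-realizations \cite[Chapter IV]{MM}. Polynomials with rational critical points, which we use for Theorem \ref{t:sym-intro}, appear for a different purpose in \cite{Ked}.

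\subsection*{Plan of the paper}
Section \ref{s:lifts} recalls the theorems that we use and introduces the variety of lifts. In Section \ref{s:line} we give two criteria for this variety to satisfy Colliot-Th\'el\`ene's conjecture. Section \ref{s:pencils} constructs the one-parameter families. Theorem \ref{t:main-intro} is proved in Section \ref{s:main}, and Theorems \ref{t:sym-intro} and \ref{t:odd-intro} in Section \ref{s:sym}.

\section{The variety of lifts}\label{s:lifts}

A \emph{variety} is smooth and geometrically integral. We call it \emph{rationally connected} if its smooth projective compactifications $X$ are geometrically rationally connected. Then $\Br(X)$ is finite modulo the image of $\Br(k)$.

\begin{definition}
A rationally connected $k$-variety $Y$ \emph{has property} \BM\ if, for a smooth projective compactification $X$ of $Y$, the set $X(k)$ is dense in the Brauer--Manin set $X(\mathbf A_k)^{\Br}$.
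\end{definition}

Property \BM\ depends only on the stable birational class of $Y$; see \cite[Section 6]{CTPS}.

\begin{theorem}[{Demeio \cite[Theorem 1.1]{Dem}}]\label{t:Demeio}
Every homogeneous space of $\SL_d$ over $k$ with finite solvable geometric stabilizers has property \BM.
\end{theorem}

A scheme over a field is \emph{split} if it has a non-empty geometrically integral open subscheme.

\begin{theorem}\label{t:fib}
Let $Y$ be a $k$-variety with a dominant morphism to $\PP^1_k$ whose generic fibre is a rationally connected variety. Let $f\colon X\to\PP^1_k$ be an extension to a smooth projective compactification of $Y$. Assume that the fibre $Y_c$ has property \BM\ for all but finitely many $c\in k$. Then $Y$ has property \BM\ in each of the following cases:
\begin{enumerate}
\item[\rm(i)] the fibres of $f$ above all closed points of $\A^1_k$ are split;
\item[\rm(ii)] $k=\Q$, and all non-split fibres of $f$ lie above rational points.
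\end{enumerate}
\end{theorem}

Case (i) is Harari's theorem \cite{Har94,Har97}, combined with \cite{GHS}; see also \cite[Section 9]{HW16}. Case (ii) is \cite[Theorem 9.28]{HW16}, which relies on the work of Matthiesen \cite{Mat}.

\begin{construction}\label{con:Y}
Let $G$ be a finite group and $R$ a solvable normal subgroup. Let $B$ be a non-empty open subset of $\A^r_k$, where $r\ge0$. Let $\psi\colon\pi_1(B)\to G/R$ be a homomorphism, and let $T\to B$ be the corresponding right $G/R$-torsor. We embed $G$ into $\SL_d(k)$ and set
\[ Z=T\times_k\SL_d,\qquad Y=Z/G, \]
where $G$ acts on both factors on the right. We call $Y$ the \emph{variety of lifts of $\psi$}.

The morphism $Z\to Y$ is a $G$-torsor. The morphism $Y\to B$ is smooth, and its fibres are homogeneous spaces of $\SL_d$ with geometric stabilizer $R$. In particular they are geometrically integral and geometrically unirational, so $Y$ is a rationally connected variety by \cite{GHS}.

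For a field $K\supseteq k$, a point $b\in B(K)$ gives a homomorphism $\psi_b\colon\Gamma_K\to G/R$, and a point $y\in Y(K)$ gives a homomorphism $\rho_y\colon\Gamma_K\to G$. Both are defined up to conjugation.
\end{construction}

\begin{lemma}\label{l:points}
Let $b\in B(K)$. A homomorphism $\rho\colon\Gamma_K\to G$ is conjugate to $\rho_y$ for some $y\in Y_b(K)$ if and only if $\rho\bmod R$ is conjugate to $\psi_b$.
\end{lemma}

\begin{proof}
The first condition says that the twist ${}_\rho Z_b={}_\rho T_b\times{}_\rho\SL_d$ has a $K$-point. The second says that ${}_\rho T_b$ has a $K$-point. The factor ${}_\rho\SL_d$ is a left torsor under $\SL_d$, so it always has a $K$-point.
\end{proof}

\begin{proposition}\label{p:spec}
In Construction \ref{con:Y}, assume that $\psi$ is surjective and that $Y$ has property \BM. Let $\rho\colon\Gamma\to G$ be a homomorphism. Put $K=k((s))$, and assume that for some $b\in B(K)$ the homomorphism $\psi_b$ is conjugate to the composite $\Gamma_K\to\Gamma\xrightarrow{\rho}G\to G/R$. Then for every finite set of places $S$ there is a \emph{surjective} homomorphism $\rho'\colon\Gamma\to G$ whose restriction to $\Gamma_v$ is conjugate to that of $\rho$ for all $v\in S$.
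\end{proposition}

\begin{proof}
By Lemma \ref{l:points}, the finite \'etale cover ${}_\rho Z\to Y$ has a $K$-point. Let $Z'$ be the connected component containing it. Since $k$ is algebraically closed in $K$, the scheme $Z'$ is geometrically integral. Choose smooth projective compactifications $X'\supseteq Z'$ and $X\supseteq Y$ such that $Z'\to Y$ extends to $X'\to X$. By properness, the $K$-point specializes to a point $x'\in X'(k)$. Let $x\in X(k)$ be its image.

Let $\mathcal A\subset\Br(X)$ be a finite set of representatives modulo $\Br(k)$. We enlarge $S$ so that the elements of $\mathcal A$ vanish on $X(k_v)$ for all $v\notin S$. For $v\in S$ we choose a point of $Z'(k_v)$ so close to $x'$ that its image $y_v\in Y(k_v)$ satisfies $\alpha(y_v)=\alpha(x)$ for all $\alpha\in\mathcal A$. As $y_v$ lifts to ${}_\rho Z$, the homomorphism $\rho_{y_v}$ is conjugate to $\rho|_{\Gamma_v}$.

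By Hilbert's irreducibility theorem there is a point $b_1\in B(k)$ for which $\psi_{b_1}$ is surjective. By the Chebotarev density theorem we can choose distinct finite places $v_g\notin S$, for $g\in G$, such that $\psi_{b_1}$ is unramified at $v_g$ with Frobenius conjugate to $gR$. Lemma \ref{l:points}, applied to the unramified homomorphism sending the Frobenius to $g$, gives a point $y_{v_g}\in Y(k_{v_g})$ for which the image of $\rho_{y_{v_g}}$ contains a conjugate of $g$.

At all other places we set $y_v=x$. Each $\alpha\in\mathcal A$ takes the same value at $y_v$ as at $x$, for every $v$. Hence $(y_v)_v\in X(\mathbf A_k)^{\Br}$. By property \BM\ there is a point $y\in Y(k)$ arbitrarily close to $y_v$ for $v\in S$ and for $v=v_g$. The conjugacy class of the homomorphism attached to a $k_v$-point of $Y$ is locally constant. So $\rho'=\rho_y$ has the required restrictions at $S$, and its image meets every conjugacy class of $G$. By Jordan's theorem, $\rho'$ is surjective.
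\end{proof}

Taking for $B$ a point, we recover a known statement.

\begin{corollary}\label{c:solv}
Let $N$ be a solvable normal subgroup of $G$, and let $\rho\colon\Gamma\to G$ be surjective modulo $N$. Then the conclusion of Proposition \ref{p:spec} holds.
\end{corollary}

\begin{proof}
Take $r=0$, $R=N$ and $\psi=\rho\bmod N$. Then $Y$ has property \BM\ by Theorem \ref{t:Demeio}.
\end{proof}

\section{Property (BM) for the variety of lifts}\label{s:line}

We keep the notation of Construction \ref{con:Y}.

\begin{proposition}\label{p:coprime}
Let $r=1$. Assume that at every closed point of $\A^1\smallsetminus B$ the image of the inertia group under $\psi$ has order prime to $|R|$. Then $Y$ has property \BM.
\end{proposition}

\begin{proof}
Let $f\colon X\to\PP^1_k$ extend $Y\to B$ to a smooth projective compactification. The fibres $Y_c$ for $c\in B(k)$ have property \BM\ by Theorem \ref{t:Demeio}. By Theorem \ref{t:fib}(i), it suffices to show that $X_c$ is split for every closed point $c\in\A^1$. For $c\in B$ this holds because $Y_c$ is geometrically integral.

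Let $c\notin B$, with residue field $\kappa$ and completed local ring $\kappa[[\varpi]]$. We choose a pseudo algebraically closed field $\kappa'\supseteq\kappa$ in which $\kappa$ is algebraically closed \cite[Proposition 13.4.6]{FJ}. Then $\Gamma_{\kappa'}$ has cohomological dimension at most $1$ \cite[Theorem 11.6.2]{FJ}. Set $K=\kappa'((\varpi))$. The inclusion $\kappa[[\varpi]]\subset K$ defines a point $b\in B(K)$. We claim that $\psi_b$ lifts to $G$.

There is an exact sequence
\[ 1\to\widehat\Z(1)\to\Gamma_K\to\Gamma_{\kappa'}\to1. \]
Let $\Pi$ be the quotient of $\Gamma_K$ by the normal subgroup $\prod_{\ell\mid|R|}\Z_\ell(1)$. By our assumption on inertia, $\psi_b$ factors through $\Pi$. For a prime $\ell$ dividing $|R|$, the kernel of $\Pi\to\Gamma_{\kappa'}$ has order prime to $\ell$. Hence $H^2(\Pi,M)=0$ for every finite $\ell$-primary $\Pi$-module $M$. Since $R$ is solvable, it has a filtration by normal subgroups of $G$ whose successive quotients are abelian $\ell$-groups for various primes $\ell$ dividing $|R|$. At each step of this filtration the obstruction to lifting lies in such a group $H^2(\Pi,M)$. So $\Pi\to G/R$ lifts to $G$, which proves the claim.

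By Lemma \ref{l:points} we have $Y_b(K)\ne\varnothing$. As $f$ is proper, the scheme
\[ \mathcal X=X\times_{\PP^1}\Spec\kappa'[[\varpi]] \]
has a section over $\kappa'[[\varpi]]$. The scheme $\mathcal X$ is regular, because $X$ is regular and $\Spec\kappa'[[\varpi]]\to\PP^1_k$ is a regular morphism. Therefore the section passes through the smooth locus of the special fibre. Thus a connected component $V$ of the smooth locus of $X_c$ has a $\kappa'$-point. The field of constants of $V$ embeds over $\kappa$ into $\kappa'$, so it equals $\kappa$. Hence $V$ is geometrically integral and $X_c$ is split.
\end{proof}

Propositions \ref{p:spec} and \ref{p:coprime} give a criterion that applies to any quotient.

\begin{corollary}\label{c:criterion}
Let $Q$ be the Galois group of an extension of $k(t)$ that is completely split at some place $t=t_0\in k$. Let $R$ be a finite solvable group whose order is prime to the orders of all inertia groups of this extension. Then every extension of $Q$ by $R$ is a Galois group over $k$.
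\end{corollary}

\begin{proof}
Apply Proposition \ref{p:spec} with $\rho$ trivial and $b=t_0$.
\end{proof}

The next lemma reduces the case $r>1$ to the case $r=1$. It is needed only in Section \ref{s:sym}. For $c\in k^j$ we denote by $Y_c$ the part of $Y$ on which the first $j$ coordinates of $\A^r$ equal $c$.

\begin{lemma}\label{l:iterate}
Let $r\ge1$. Assume that the projection $B\to\A^{r-1}$ is surjective, and that there is a dense open subset $W\subseteq\A^{r-1}$ such that $Y_c$ has property \BM\ for all $c\in W(k)$. Then $Y$ has property \BM.
\end{lemma}

\begin{proof}
Let $W_j\subseteq\A^j$ be the image of $W$, which is open. We show by descending induction on $j$ that $Y_c$ has property \BM\ for all $c\in W_j(k)$. The case $j=r-1$ is the hypothesis, and the case $j=0$ is the conclusion.

Let $j<r-1$ and $c\in W_j(k)$. The $(j+1)$-st coordinate is a smooth surjective morphism $Y_c\to\A^1$. Its geometric fibres are varieties of lifts over non-empty open subsets of affine spaces, so they are integral and rationally connected. In particular, in any compactification the fibres above closed points of $\A^1$ are split. For all but finitely many $a\in k$ we have $(c,a)\in W_{j+1}(k)$. Now Theorem \ref{t:fib}(i) applies.
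\end{proof}

\section{Pencils with alternating monodromy}\label{s:pencils}

\begin{definition}
Let $K$ be a field of characteristic $0$, and let $n\ge5$. A \emph{pencil of degree $n$} over $K$ is a finite cover of $\PP^1_K$ of degree $n$ by a smooth curve such that:
\begin{enumerate}
\item it is \'etale above $0$ and $\infty$;
\item its geometric monodromy group is $A_n$;
\item its inertia group at every branch point is generated by a $3$-cycle.
\end{enumerate}
\end{definition}

\begin{theorem}[{Mestre \cite{Mes}; see also \cite[Section 9.3]{Ser}}]\label{t:Mestre}
Let $n\ge5$ be odd. There is a dense open subset $\mathcal U$ of the space of monic polynomials of degree $n$ with the following property. Every $P\in\mathcal U(K)$ is separable, and there is a polynomial $Q\in K[x]$ of degree $n-1$, prime to $P$, such that the cover $P/Q\colon\PP^1\to\PP^1$ has geometric monodromy group $A_n$ and all its non-trivial inertia groups are generated by $3$-cycles.
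\end{theorem}

\begin{lemma}\label{l:pencil}
Every \'etale $K$-algebra $E$ of degree $n\ge5$ is the fibre above $0$ of a pencil of degree $n$.
\end{lemma}

\begin{proof}
It suffices to find a cover satisfying (2) and (3) with fibre $E$ above some $K$-point. Indeed, $K$ is infinite, so a change of coordinate then gives (1).

Let $n$ be odd. The characteristic polynomial defines a dominant morphism from the affine space underlying $E$ to the space of monic polynomials of degree $n$. So $E\cong K[x]/(P)$ for some $P\in\mathcal U(K)$, and we take $P/Q$.

Let $n$ be even. We apply the odd case to $E\times K$ and obtain $\varphi\colon\PP^1\to\PP^1$ of degree $n+1$, with a $K$-point $x_0\in\varphi^{-1}(0)$ corresponding to the factor $K$. We remove the diagonal component from the curve $\varphi(x)=\varphi(x')$, normalize, and project to the $x$-line. This cover has degree $n$, and its fibre above $x_0$ is $E$. Its geometric monodromy group is the stabilizer $A_n$ of a point in $A_{n+1}$. Its inertia groups are the intersections of those of $\varphi$ with this stabilizer, so each is trivial or generated by a $3$-cycle.
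\end{proof}

We now allow several alternating factors. The wreath product $S_n\wr S_m$ acts faithfully on its normal subgroup $A_n^m$ by conjugation, and the quotient is $(\Z/2)\wr S_m$.

\begin{definition}\label{d:layer}
A normal subgroup $\bar N$ of a finite group $\bar G$ is an \emph{alternating layer} if there is an isomorphism $\bar N\cong A_n^m$, with $n\ge5$, under which $\bar G$ acts on $\bar N$ through the subgroup $S_n\wr S_m$ of $\Aut(A_n^m)$.
\end{definition}

For $n\ne6$ we have $\Aut(A_n^m)=S_n\wr S_m$, so the condition on the action is automatic.

\begin{proposition}\label{p:layer}
Let $\bar N$ be an alternating layer of $\bar G$.
\begin{enumerate}
\item[\rm(i)] $\bar N$ has a complement in $\bar G$.
\item[\rm(ii)] For every homomorphism $\bar\rho\colon\Gamma\to\bar G$ there are an open subset $B\subset\A^1_k$ containing $0$ and a homomorphism $\psi\colon\pi_1(B)\to\bar G$ such that $\psi_0=\bar\rho$, the image of $\pi_1(B_\kbar)$ is $\bar N$, and the image of every inertia group has order dividing $3$.
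\end{enumerate}
\end{proposition}

\begin{proof}
Consider the natural homomorphism
\begin{equation}\label{e:fibre}
\bar G\longrightarrow(S_n\wr S_m)\times_{(\Z/2)\wr S_m}(\bar G/\bar N).
\end{equation}
It is injective because $\bar N$ has trivial centre. Both sides have the same order, so it is an isomorphism. The subgroup $\langle(1\,2)\rangle\wr S_m$ is a complement of $A_n^m$ in $S_n\wr S_m$. Its preimage in $\bar G$ is therefore a complement of $\bar N$, which proves (i).

We prove (ii). Through $\bar\rho$, the group $\Gamma$ acts on the set $\Omega=\{1,\dots,m\}\times\{1,\dots,n\}$ and on its quotient $\{1,\dots,m\}$. These actions define an \'etale $k$-algebra $k'$ of degree $m$ and an \'etale $k'$-algebra $E$ of rank $n$. Applying Lemma \ref{l:pencil} over each factor of $k'$, we obtain a cover $D\to\PP^1_{k'}$ of degree $n$ with fibre $E$ above $0$. Over $\kbar$ it becomes a family of $m$ pencils, with non-empty sets of branch points $\Sigma_1,\dots,\Sigma_m\subset\kbar^\times$.

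Composing this cover with multiplication by $\lambda\in k'^\times$ does not change the fibre above $0$. It replaces $\Sigma_j$ by $\lambda_j\Sigma_j$, where $\lambda_1,\dots,\lambda_m$ are the images of $\lambda$ under the $m$ homomorphisms $k'\to\kbar$. Since $k'^\times$ is Zariski dense in $(\kbar^\times)^m$, we may assume that the sets $\Sigma_j$ are pairwise disjoint. Their union is $\Gamma$-stable, and we let $B\subset\A^1_k$ be its complement.

The tower $D\to\PP^1_{k'}\to\PP^1_k$ is \'etale above $B$, and its geometric fibre above $0$ is $\Omega$. It defines a homomorphism
\[ \psi'\colon\pi_1(B)\to S_n\wr S_m \]
whose restriction to the section $\Gamma\to\pi_1(B)$ at $0$ is the one induced by $\bar\rho$. The geometric monodromy group $H=\psi'(\pi_1(B_\kbar))$ lies in $A_n^m$ and maps onto each factor. The inertia group at a point of $\Sigma_j$ is generated by a $3$-cycle in the $j$-th factor alone, because the other pencils are \'etale there. So $H$ meets each factor in a non-trivial normal subgroup of that factor, and hence $H=A_n^m$.

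It follows that the composite of $\psi'$ with the projection to $(\Z/2)\wr S_m$ factors through $\Gamma$. Restricting to the section at $0$, we see that it is the homomorphism induced by $\bar\rho$. By \eqref{e:fibre}, the homomorphism $\psi'$ and the composite $\pi_1(B)\to\Gamma\to\bar G/\bar N$ together define a homomorphism $\psi\colon\pi_1(B)\to\bar G$. It has the required properties.
\end{proof}

\section{Groups with alternating composition factors}\label{s:main}

\begin{proposition}\label{p:step}
Let $R\subseteq N$ be normal subgroups of a finite group $G$. Assume that $R$ is solvable of order prime to $3$ and that $N/R$ is an alternating layer of $G/R$. Let $\rho\colon\Gamma\to G$ be surjective modulo $N$. Then for every finite set of places $S$ there is a surjective homomorphism $\rho'\colon\Gamma\to G$ whose restriction to $\Gamma_v$ is conjugate to that of $\rho$ for all $v\in S$.
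\end{proposition}

\begin{proof}
Let $\psi\colon\pi_1(B)\to G/R$ be given by Proposition \ref{p:layer}(ii) for $\bar\rho=\rho\bmod R$. Its image contains $N/R$ and the image of $\bar\rho$, so $\psi$ is surjective. By Proposition \ref{p:coprime} the variety of lifts of $\psi$ has property \BM. Now we apply Proposition \ref{p:spec} with $b=0$.
\end{proof}

\begin{definition}\label{d:adm}
A finite group $G$ is \emph{admissible} if it has a series of normal subgroups
\[ G=G_0\supseteq G_1\supseteq\dots\supseteq G_r=1 \]
such that $G/G_1$ is solvable and, for $1\le i<r$, the factor $G_i/G_{i+1}$ is of one of the following types:
\begin{enumerate}
\item[(a)] it is solvable of order prime to $3$;
\item[(b)] it is solvable and has a complement in $G/G_{i+1}$;
\item[(c)] it is an alternating layer of $G/G_{i+1}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:admissible}
Let $G$ be an admissible group, and let $S$ be a finite set of places of $k$. Then there is a surjective homomorphism $\Gamma\to G$ that is trivial on $\Gamma_v$ for all $v\in S$.
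\end{theorem}

\begin{proof}
We argue by induction on $|G|$. If all factors $G_i/G_{i+1}$ with $i\ge1$ are of type (a), then $G$ is solvable, and we apply Corollary \ref{c:solv} with $N=G$ and $\rho$ trivial.

Otherwise, let $i\ge1$ be the largest index for which $G_i/G_{i+1}$ is not of type (a). Set $N=G_i$ and $R=G_{i+1}$. Then $R$ is solvable of order prime to $3$, and $N\ne R$. The subgroup $N/R$ has a complement $C/R$ in $G/R$, by definition for type (b) and by Proposition \ref{p:layer}(i) for type (c). Thus $C$ is a proper subgroup of $G$ with $CN=G$ and $C\cap N=R$.

We check that $C$ is admissible, using the series $C_j=C\cap G_j$. For $j\le i$ the natural map $C/C_j\to G/G_j$ is an isomorphism. So $C/C_1$ is solvable, and for $1\le j<i$ the factor $C_j/C_{j+1}$ has the same type as $G_j/G_{j+1}$. Since $C_i=R$, all the remaining factors are of type (a).

By induction there is a surjective homomorphism $\rho\colon\Gamma\to C$ that is trivial on $\Gamma_v$ for all $v\in S$. As a homomorphism to $G$, it is surjective modulo $N$. If $N/R$ is of type (b), then $N$ is solvable and we conclude by Corollary \ref{c:solv}. If $N/R$ is of type (c), we conclude by Proposition \ref{p:step}.
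\end{proof}

\begin{corollary}\label{c:main}
A group $G$ as in Theorem \ref{t:main-intro} is admissible. Hence that theorem holds.
\end{corollary}

\begin{proof}
Set $G_1=G^\infty$, and let $G_1\supset G_2\supset\dots\supset G_r=1$ be a series whose factors are chief factors of $G$. Each factor is an elementary abelian $\ell$-group with $\ell\ne3$, or is isomorphic to $A_n^m$ with $n\ge5$ and $n\ne6$. So it is of type (a) or (c).
\end{proof}

\begin{remark}\label{r:three}
The condition at $3$ is used only to show, in Proposition \ref{p:coprime}, that the fibres above the branch points are split. By \cite[Section 9]{HW16}, Conjecture 9.1 of that paper implies Theorem \ref{t:fib} without any condition on the non-split fibres. So this conjecture would remove the condition at $3$ from Theorem \ref{t:main-intro}.
\end{remark}

\begin{remark}
When $R$ is abelian, Proposition \ref{p:step} needs only Borovoi's theorem \cite{Bor} in place of Theorem \ref{t:Demeio}.
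\end{remark}

\section{Extensions of symmetric groups}\label{s:sym}

For symmetric groups we can make all branch points rational, and then the order of $R$ does not matter. We shall not exhibit a single family with rational branch points and a completely split fibre. Instead we let the branch points vary, and we find the split fibre over a field of Laurent series.

\begin{theorem}\label{t:sym}
Let $G$ be an extension of $S_{n_1}\times\dots\times S_{n_r}$ by a finite solvable group $R$, and let $S$ be a finite set of places of $\Q$. Then there is a surjective homomorphism $\Gamma_\Q\to G$ that is trivial on $\Gamma_v$ for all $v\in S$.
\end{theorem}

\begin{proof}
We may assume that all $n_i\ge2$, and we argue by induction on $r$. The case $r=0$ follows from Corollary \ref{c:solv}. For $r\ge1$, write $G/R=Q\times S_n$ with $n=n_r$, and let $C\subset G$ be the preimage of $Q$. By induction there is a surjective homomorphism $\rho\colon\Gamma_\Q\to C$ that is trivial on $\Gamma_v$ for all $v\in S$.

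For $\beta=(\beta_1,\dots,\beta_{n-1})$ we set
\[ f_\beta(x)=n\int_0^x(u-\beta_1)\cdots(u-\beta_{n-1})\,du . \]
Let $B\subset\A^{n-1}\times\A^1$ be the set of points $(\beta,t)$ for which $f_\beta(x)-t$ is separable. It is the complement of the hypersurfaces $t=f_\beta(\beta_i)$. The roots of $f_\beta(x)-t$ define a homomorphism $\pi_1(B)\to S_n$. Together with $\rho\bmod R$, it gives a homomorphism $\psi\colon\pi_1(B)\to Q\times S_n$.

Over $\overline\Q$, every monic polynomial of degree $n$ has the form $f_\beta-t$. If $f_\beta$ has $n-1$ distinct critical values, then its monodromy group is transitive and generated by transpositions, so it is $S_n$. Hence $\psi$ is surjective.

Let $Y$ be the variety of lifts of $\psi$. For $\beta\in\Q^{n-1}$, the morphism $Y_\beta\to\PP^1$ has geometrically integral fibres outside the rational points $f_\beta(\beta_1),\dots,f_\beta(\beta_{n-1}),\infty$. So $Y_\beta$ has property \BM\ by Theorems \ref{t:Demeio} and \ref{t:fib}(ii). By Lemma \ref{l:iterate}, $Y$ has property \BM.

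Over $K=\Q((s))$, consider the polynomial
\[ g(x)=(x-s)(x-s^2)\cdots(x-s^n). \]
The coefficient of $x^{n-j}$ in $g$ has valuation $j(j+1)/2$. For $0\le j\le n-1$, the coefficient of $x^{n-1-j}$ in $g'$ has the same valuation. Thus the Newton polygon of $g'$ consists of $n-1$ segments of horizontal length $1$ with distinct slopes, and $g'$ has $n-1$ roots $\beta_1,\dots,\beta_{n-1}$ in $K$. Then $g=f_\beta-t$ with $t=-g(0)$. Since $g$ has $n$ distinct roots in $K$, the point $b=(\beta,t)$ lies in $B(K)$ and the $S_n$-component of $\psi_b$ is trivial. So $\psi_b$ is induced by $\rho$, and Proposition \ref{p:spec} completes the proof.
\end{proof}

Theorem \ref{t:sym-intro} is the case $S=\{\infty\}$. We turn to the homogeneous space \eqref{e:X}.

\begin{theorem}\label{t:odd}
Let $N$ be a normal subgroup of a finite group $G$, and let $L/k$ be a Galois extension with group $G/N$. Assume that $N$ is an extension of $S_n^m$ by a group $R$ of odd order, where $n\ge5$ and $n\ne6$. Then $X(L,G)$ has property \BM.
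\end{theorem}

\begin{proof}
The group $R$ is solvable by the Feit--Thompson theorem. It is the largest solvable normal subgroup of $N$, so it is normal in $G$. The group $N/R\cong S_n^m$ has trivial centre and automorphism group $S_n\wr S_m$. Hence $G/R$ acts by permutation of the coordinates on $V=(\A^n)^m$. Let $V^0\subset V$ be the open subset on which the coordinates within each of the $m$ blocks are pairwise distinct. Then $G/R$ acts freely on
\[ T=\Spec L\times_kV^0. \]

Let $k'$ be the \'etale $k$-algebra of degree $m$ defined by the action of $\Gal(L/k)$ on the blocks. The monic polynomials of degree $n$ over $k'$ form an affine space $\A^{mn}_k$. The quotient $B=T/(G/R)$ is the open subset of separable polynomials in this space. The variety of lifts of the torsor $T\to B$ is
\[ Y=(\Spec L\times V^0\times\SL_d)/G . \]
It is open in the vector bundle $(\Spec L\times V\times\SL_d)/G$ over $X(L,G)$. So it suffices to show that $Y$ has property \BM.

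We choose coordinates on $\A^{mn}_k$ such that the lines parallel to the last axis are the lines $t\mapsto P-t$. Each of these lines meets $B$. Over $\kbar$, a point $P$ is an $m$-tuple of polynomials $(P_1,\dots,P_m)$. The condition that all derivatives $P_j'$ be separable depends only on the line, and it defines a dense open subset $W\subset\A^{mn-1}$.

On a line belonging to $W(k)$, every root of $P_j-t$ has multiplicity at most $2$. So the inertia groups at the closed points of $\A^1$ have order at most $2$, which is prime to $|R|$. By Proposition \ref{p:coprime}, the part of $Y$ above such a line has property \BM. By Lemma \ref{l:iterate}, so does $Y$.
\end{proof}

\begin{remark}
Take $G=N$ in Theorem \ref{t:odd}. As in \cite[Corollary 1.2]{Dem}, it follows from \cite[Corollary 6.3]{LA} that the localization map
\[ H^1(k,G)\to\prod_{v\in S}H^1(k_v,G) \]
is surjective for every finite set $S$ containing no finite place that divides $|G|$.
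\end{remark}

\end{document}
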